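\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\db}{\bar\partial}
\newcommand{\loc}{{\mathrm{loc}}}
\newcommand{\far}{{\mathrm{far}}}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fz}{\mathfrak z}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Asymptotic stability of the cubic Klein--Gordon soliton]{Codimension one asymptotic stability of the soliton\\ for the 1D focusing cubic Klein--Gordon equation}
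\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the soliton of the focusing cubic Klein--Gordon equation on the line is asymptotically stable, with decay rate $t^{-1/2}$ for all times, under small, even, smooth, compactly supported perturbations on its center-stable manifold. The linearized operator has a threshold resonance whose quadratic self-interaction has no null structure. For this reason decay was known only with a logarithmic loss and up to exponentially long times. We show that the loss saturates: the logarithmic phase correction of the threshold oscillation detunes the resonant source that this oscillation generates. Saturation occurs at amplitudes that need not be small. To reach them, we measure the radiation with the scattering transform of the sine-Gordon equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

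\subsection{Main result}
The focusing cubic Klein--Gordon equation
\begin{equation}\label{KG}
\partial_t^2\phi-\partial_x^2\phi+\phi-\phi^3=0,\qquad (t,x)\in\R\times\R,
\end{equation}
has the static soliton $Q(x)=\sqrt2\sech x$. The perturbation $v=\phi-Q$ solves
\begin{equation}\label{veq}
\partial_t^2v+Lv=3Qv^2+v^3,\qquad L=-\partial_x^2+1-6\sech^2x .
\end{equation}
The spectrum of $L$ consists of $[1,\infty)$, the eigenvalue $0$ with the odd eigenfunction $Q'$, and the eigenvalue $-3$ with the normalized eigenfunction $Y=\frac{\sqrt3}2\sech^2x$. There is also a threshold resonance,
\[
L\varphi=\varphi,\qquad \varphi(x)=1-\tfrac32\sech^2x .
\]

Because of the negative eigenvalue, even perturbations can stay small only on a set of codimension one, the center-stable manifold. The asymptotic stability problem asks whether they then decay. L\"uhrmann and Schlag \cite{LS24} obtained the bound $\eps t^{-1/2}\log t$ for localized data of size $\eps$, for times up to $\exp(c\eps^{-1/4})$. To our knowledge, it has remained open whether such solutions converge to $Q$ in any sense. We prove that they do.

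\begin{theorem}\label{main}
Fix $R\ge1$ and a real even function $Z\in C_c^\infty([-R,R])$ with $\langle Z,Y\rangle=1$. There exist $n\in\mathbb N$ and $\eps_0,\eta_0,C>0$ with the following property. Let $v_0,v_1$ be real, even, supported in $[-R,R]$, and
\[
\eps:=\|v_0\|_{H^{n+1}}+\|v_1\|_{H^n}\le\eps_0 .
\]
\begin{enumerate}
\item Center-stable manifold: there is exactly one $h\in\R$ for which the solution of \eqref{KG} with data $(Q+v_0+hZ,v_1)$ exists for all $t\ge0$ and satisfies
\[
\sup_{t\ge0}\|(\phi-Q,\partial_t\phi)\|_{H^1\times L^2}\le\eta_0 .
\]
Moreover $|h|\le C\eps$.
\item Dispersive decay: for this solution and all $t\ge0$,
\begin{equation}\label{maindecay}
\|\phi(t)-Q\|_{L^\infty}\le C\,\frac{\min\{1,\eps\log(2+t)\}}{\sqrt{1+t}} .
\end{equation}
Also $\|\partial_{t,x}(\phi-Q)\|_{L^\infty}\le C\eps(1+t)^{-1/3}$, so the local energy of $\phi-Q$ tends to zero.
\item Local asymptotics: there are $\fh\in\mathbb C$ and $\nu\le0$ with $|\fh|^2\le C|\nu|\le C^2\eps^2$ such that, uniformly for $x$ in bounded sets and $t\ge1$,
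\[
\phi(t,x)=Q(x)+\frac{2}{\sqrt{6t}}\Re\big(\fh\,e^{i(t+\nu\log t)}\big)\varphi(x)+O(\eps t^{-3/5}).
\]
\end{enumerate}
\end{theorem}

Two remarks are in order.

\begin{remark}
If the solution with data $(Q+v_0,v_1)$ stays in the $\eta_0$-neighborhood of $Q$, then $h=0$ and the theorem applies to it. Our class of data is smaller than the weighted Sobolev class of \cite{LS24}. We do not treat perturbations without symmetry or perturbations in the energy space.
\end{remark}

\begin{remark}
The proof shows how the logarithm saturates. Let $b(t,\theta)$ be the nonlinear Fourier transform of the radiation at frequency $\sinh\theta$. For $\cosh\theta$ near $2$, Proposition~\ref{resonant} gives
\begin{equation}\label{rabi}
|b(t,\theta)|=\frac{|\gamma|}{\sqrt{\nu^2+|\gamma|^2}}\,
\Big|\sin\Big(\sqrt{\nu^2+|\gamma|^2}\,\log\min\big\{t,|\cosh\theta-2|^{-1}\big\}\Big)\Big|+O(\eps),
\end{equation}
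where $|\gamma|$ is proportional to $|\fh|^2$. The first term is understood as $0$ if $\gamma=0$. For $\log t\ll\eps^{-2}$ it exhibits the logarithmic growth found in \cite{LLS,LS24}. At later times it oscillates, with an amplitude that carries no factor of $\eps$. This is why the first entry of the minimum in \eqref{maindecay} is $1$.
\end{remark}

\subsection{Main challenges and outline of the proof}
We start from the treatment of threshold resonances in Li's proof of asymptotic stability for the cubic Schr\"odinger soliton \cite{Li25}, which builds on \cite{Li23,LL24,LS23,CL24}. There the radiation near the soliton is split into a threshold oscillation of size $t^{-1/2}$ and a remainder of size $t^{-1+\delta}$. The quadratic nonlinearity becomes an explicit oscillating source of size $t^{-1}$, plus a localized error of size $t^{-3/2+\delta}$. The source is integrated by parts in time, which a null structure makes possible, and the error is absorbed by local smoothing. Sections~\ref{sec:local} and~\ref{sec:profile} follow this scheme. For \eqref{KG}, however, the null structure fails at the frequencies $\pm\sqrt3$, see \cite{LS24}.

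\emph{A substitute for the null structure.} The threshold oscillation has the form $\fh t^{-1/2}e^{i(t+\nu\log t)}$, where $|\nu|\gtrsim|\fh|^2$ because of the cubic nonlinearity. At the resonant frequencies the source is therefore a multiple of $\fh^2t^{-1+2i\nu}$, whose primitive has size $|\fh|^2/|\nu|\lesssim1$. So the integration by parts is still possible, in the variable $\log t$. But it yields a bounded quantity rather than a small one, and small data arguments for the cubic term do not apply.

\emph{A nonlinear profile.} After a Darboux transformation and a cubic normal form, the radiation solves
\[
\partial_t^2u-\partial_x^2u+\sin u=F,
\]
where $F$ consists of localized terms and quintic terms. We use the sine-Gordon scattering matrix of $u(t)$ as the profile. It is unitary, it changes only through $F$, and its Jost functions are bounded by $1$ whatever the size of $u$. At the resonant frequencies it satisfies a linear ODE that we solve explicitly, which gives \eqref{rabi}. Since $|\gamma|\lesssim|\nu|$, the coefficient $|b|$ stays away from $1$. Hence the Lax operator acquires no eigenvalues, that is, no breathers form.

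\emph{Decay from the profile.} We recover $u$ by a $\db$ argument. No smallness is needed, because the Jost functions are bounded in advance. No weighted energy estimates are needed either: by finite speed of propagation the profile at time $t$ is holomorphic in a strip of width $1/t$, so it suffices to bound its increments over dyadic time intervals.

\subsection{Related literature}
For the nonlinearity $|\phi|^{p-1}\phi$ and even data, scattering on the center-stable manifold was proved for $p>5$ in \cite{KNS}. Local asymptotic stability was proved for $p>3$ in \cite{KMM} and for $p=2$ in \cite{LL23}. In these cases there is no even threshold resonance. The case $p=3$ was studied numerically in \cite{BCS}. Besides \cite{LS24}, Palacios and Pusateri \cite{PP} control its local energy, in a time-averaged sense, on exponentially long intervals.

The logarithmic slow-down caused by a resonant quadratic source was discovered in \cite{LLS,LLSS}, for models without a constant coefficient cubic term. Global results with both a threshold resonance and a long-range cubic term have relied on a null structure \cite{LS23,CL24,LL24,Li25} or on a vanishing condition at zero frequency \cite{GP}. The related difficulty caused by internal modes is the subject of the recent papers \cite{CDKP,CLY}.

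Several tools below are borrowed. The Lax pair is classical \cite{FT}. Following scattering data under a non-integrable perturbation goes back to Kaup \cite{Kaup}, and Deift and Zhou \cite{DZ02} made this rigorous for all times for the defocusing Schr\"odinger equation. The triangular factorizations and the scaling at the stationary point come from the nonlinear steepest descent method \cite{DZ93}. We use its $\db$ form \cite{MM,DM}, which was applied to the sine-Gordon equation in \cite{CLL}. The Darboux transformation is the one in \cite{KMM,LS24}, and the cubic normal form is of Shatah's type \cite{Sh}.

\section{Notation}

\noindent\emph{Parameters.} We shift time so that the data are given at $t=1$. We choose, in this order, an absolute constant $c_*>0$ (see Proposition~\ref{resonant}), a small absolute constant $\delta>0$, a large integer $n$, a large number $M$, and $\eps_0$. Put
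\[
\eps_1=M\eps,\qquad \eps_2=M^{1/2}\eps,
\]
so that $\eps_1^2\ll\eps$. Implicit constants may depend on $R,Z,c_*,\delta,n$, but not on $M$, $\eps$, or time. The symbol $t^{p+}$ means $t^{p+C\delta}$ with an absolute constant $C$. We write $K=K(t)=10\,t^{C_0\delta}$, where $C_0$ is the absolute constant fixed in Corollary~\ref{cons}.

We denote by $\chi$ a smooth non-increasing function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The Pauli matrices are $\sigma_1,\sigma_2,\sigma_3$, the matrix units are $E_{ij}$, and $\Box=\partial_t^2-\partial_x^2$.

\medskip\noindent\emph{Spectral parameters.} We set
\[
\lambda=e^\theta,\qquad k=\sinh\theta,\qquad \omega=\cosh\theta,\qquad \Theta=kx+\omega t .
\]
For $\theta=\theta_1+i\theta_2$ let $\kappa=\Im k$ and $V=\tanh\theta_1$. Then
\begin{equation}\label{imag}
\Im\omega=\kappa V,\qquad \Im\Theta=\kappa(x+tV).
\end{equation}
Conditions such as $|\kappa|\le c$ refer to $|\theta_2|\le\pi/4$. In weights and cutoffs, $\omega$ means $\cosh\theta_1$. Lebesgue norms of functions of $\theta$ are taken with respect to $d\theta$. The interval $J=[1,1.6]$ contains the positive solution of $\cosh\theta=2$.

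\medskip\noindent\emph{Quasi-local operators.} A $j$-linear operator $\mathcal T$ is \emph{quasi-local} if there are $c,n_0>0$ such that for all $i$,
\[
|\partial_x^i\mathcal T(f_1,\dots,f_j)(x)|\lesssim_i\sum_{i_1+\dots+i_j\le i+n_0}\ \prod_{l=1}^j\sup_y e^{-c|x-y|}|\partial^{i_l}f_l(y)| .
\]
It is \emph{localized} if this holds with an extra factor $e^{-c|x|}$. Compositions of quasi-local operators are quasi-local, and they are localized if one factor is. A multilinear Fourier multiplier whose symbol is holomorphic and polynomially bounded in a tube $|\Im k_l|<c$ is quasi-local.

\section{Spectral Theory and the Nonlinear Fourier Transform}

\subsection{The linearized operator}
Let $D_\ell=\partial_x+\ell\tanh x$ and $L_0=1-\partial_x^2$. Define
\[
\Omega=D_2^*D_1^*\big(L_0(L_0+3)\big)^{-1/2},\qquad
\fm_\pm(k)=\frac{(1\mp ik)(2\mp ik)}{\sqrt{(1+k^2)(4+k^2)}},\qquad \chi_\pm=\tfrac12(1\pm\tanh x).
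\]
Note that $\fm_\pm(k)\fm_\pm(-k)=1$.

\begin{lemma}\label{wave}
We have $\Omega^*L=L_0\Omega^*$ and $\Omega1=\varphi$. The operator $\Omega$ preserves parity, and $v=\Omega\Omega^*v+\langle v,Y\rangle Y$ for even $v$. Both $\Omega$ and $\Omega^*$ are quasi-local, with
\begin{equation}\label{Ombound}
|\Omega f(x)|+|\Omega^*f(x)|\lesssim\sup_ye^{-c|x-y|}|f(y)| .
\end{equation}
Up to a localized cubic operator,
\begin{equation}\label{twist}
\Omega^*(\Omega w)^3=w^3+\sum_\pm\chi_\pm\mathcal T_\pm(w),\qquad \mathcal T_\pm(w):=\fm_\pm(D)^{-1}\big(\fm_\pm(D)w\big)^3-w^3 .
\end{equation}
\end{lemma}

\begin{proof}
One checks that $D_2^*D_2=L+3$, $D_2D_2^*=D_1^*D_1+3$ and $D_1D_1^*=L_0$. This gives the intertwining relation. It also shows that $\Omega$ is an isometry onto the orthogonal complement of $\ker D_1D_2=\operatorname{span}\{Y,Q'\}$. The formula for $\Omega1$ is a direct computation.

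The operator $\Omega$ is a sum of polynomials in $\tanh x$ times the multipliers $k^j((1+k^2)(4+k^2))^{-1/2}$, $j\le2$. Their kernels are exponentially decaying finite measures, whence \eqref{Ombound}. Replacing the coefficients by their limits at $\pm\infty$ shows that $\Omega-\sum_\pm\chi_\pm\fm_\pm(D)$ is localized. Commutators of $\chi_\pm$ with these multipliers are localized, and $\chi_+\chi_-$ decays exponentially. This proves \eqref{twist}.
\end{proof}

\subsection{The sine-Gordon scattering transform}
Let $u(t,x)$ be real, sufficiently smooth and supported in $|x|\le4Rt$. Put $F=\Box u+\sin u$. The matrices
\begin{align*}
\mathsf X&=\tfrac i4u_t\sigma_1-\tfrac{i\omega}2\sin\tfrac u2\,\sigma_2+\tfrac{ik}2\cos\tfrac u2\,\sigma_3,\\
\mathsf T&=\tfrac i4u_x\sigma_1-\tfrac{ik}2\sin\tfrac u2\,\sigma_2+\tfrac{i\omega}2\cos\tfrac u2\,\sigma_3
\end{align*}
satisfy
\begin{equation}\label{curv}
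\partial_t\mathsf X-\partial_x\mathsf T+[\mathsf X,\mathsf T]=\tfrac i4F\sigma_1 .
\end{equation}
Let $\Phi_\pm$ solve $\partial_x\Phi_\pm=\mathsf X\Phi_\pm$, with $\Phi_\pm=e^{i\Theta\sigma_3/2}$ for $\pm x\gg1$. Denote by $\psi_+=e^{i\Theta/2}m_+$ the first column of $\Phi_+$, and by $\psi_-=e^{-i\Theta/2}m_-$ the second column of $\Phi_-$. For real $\lambda$ the matrices $\Phi_\pm$ belong to $SU(2)$, and we define
\[
S=\Phi_-^{-1}\Phi_+=\begin{pmatrix}a&-\bar b\\ b&\bar a\end{pmatrix},\qquad r_+=\frac ba,\qquad r_-=\frac{\bar b}a .
\]
Thus $a=\det(m_+,m_-)$ and $|a|^{-2}=1+|r_\pm|^2$. The functions $\Phi_\pm$ and $S$ extend holomorphically to $\lambda\ne0$. We write $r$ for either of $r_\pm$. There is the symmetry $\mathsf X(-\bar\lambda)=\sigma_3\overline{\mathsf X(\lambda)}\sigma_3$. If $u$ is even, then also
\begin{equation}\label{parity}
S(t,-\theta)=\sigma_3S(t,\theta)^{-1}\sigma_3 .
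\end{equation}

\begin{lemma}\label{direct}
Let $G=e^{-iu\sigma_1/4}$.
\begin{enumerate}
\item For $\Im\lambda\ge0$ we have $|m_\pm|\le1$. For $|x|\lesssim t$, the matrices $\Phi_\pm$ and $S$ are $O(e^{Ct|\kappa|})$.
\item We have $a\to1$ as $\lambda\to0,\infty$ in $\Im\lambda\ge0$. Along non-real rays in the upper half-plane,
\[
(m_+,m_-)=G\big(I+\lambda^{-1}M_\infty+o(\lambda^{-1})\big)\ \text{ at }\infty,\qquad
(m_+,m_-)=G^{-1}\big(I+\lambda M_0+o(\lambda)\big)\ \text{ at }0,
\]
where $(M_\infty)_{12}=-\frac12(u_t+u_x)$ and $(M_0)_{12}=\frac12(u_t-u_x)$.
\item For real $\lambda$ we have $(\partial_t-\mathsf T)\Phi_\pm=O(\|F\|_{L^1_x})$. Moreover,
\begin{gather}
S^{-1}\partial_tS=-\tfrac i4\int F\,\Phi_+^{-1}\sigma_1\Phi_+\,dx,\label{Sdot}\\
\partial_tr_\pm=-\frac i{4a^2}\int F\,e^{\pm i\Theta}\big(m_{\pm,1}^2-m_{\pm,2}^2\big)\,dx .\label{rdot}
\end{gather}
\item Suppose $|\partial_x^i(u,u_t,u_x)|\le AB^i$ for $i\le n'$, with $B\ge\max\{1,A\}$. Then
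\[
|b|\lesssim_{n'}tA(B/|k|)^{n'}\qquad\text{for real }|k|\ge B .
\]
If $t=1$ and $A\le1$, then $S=I+O(A)$ for $|\kappa|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{imag}, the Hermitian part of $\mathsf X$ has norm at most $|\kappa|/2$. So $|m_+|$ is non-decreasing and $|m_-|$ is non-increasing in $x$ when $\kappa\ge0$. This gives (1).

The substitutions $\Phi=G^{\pm1}\tilde\Phi$ turn $\mathsf X$ into $\frac{ik}2\sigma_3+U_\pm$, where
\[
U_\pm=\tfrac i4(u_t\pm u_x)\sigma_1\mp\tfrac i4\lambda^{\mp1}\big((\cos u-1)\sigma_3\pm\sin u\,\sigma_2\big).
\]
We use $U_+$ for $|\lambda|\ge1$ and $U_-$ for $|\lambda|\le1$. Then (2) and the last claim of (4) follow from the Volterra equations, with one integration by parts for (2).

For the first claim of (4), conjugate by $e^P$, where $P$ is off-diagonal and $\frac{ik}2[\sigma_3,P]$ cancels the off-diagonal part of $U_\pm$. The new off-diagonal part is smaller by a factor $O(B/|k|)$, at the cost of one derivative. The conjugation is unitary and equals $I$ outside the support of $u$. Repeating it $n'$ times gives the bound.

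Finally, \eqref{curv} gives
\[
\Phi_\pm^{-1}(\partial_t-\mathsf T)\Phi_\pm=\tfrac i4\int_{\pm\infty}^xF\,\Phi_\pm^{-1}\sigma_1\Phi_\pm\,dx' .
\]
Together with $\Phi_+=\Phi_-S$, this yields \eqref{Sdot} and the same formula for $(\partial_tS)S^{-1}$ with $\Phi_-$ in place of $\Phi_+$. Their off-diagonal entries give \eqref{rdot}.
\end{proof}

\section{Decay Estimates}

In this section we assume that $|a(t,\lambda)|\ge c_*$ for $\Im\lambda\ge0$, and that $r(t)=O(\omega^{-10})$ on the real line. Note that $a$ is then an outer function.

\subsection{Recovering the solution from the profile}
Fix $(t,x)$ and $V_0\in\R$. Let $\lambda_0>0$ be the point at which $V=V_0$. If $V_0\le-1$ put $\lambda_0=0$, and if $V_0\ge1$ put $\lambda_0=\infty$. Define
\[
d(\lambda)=\exp\Big(\frac1{\pi i}\int_{|s|>\lambda_0}\frac{\log|a(t,s)|}{s-\lambda}\,ds\Big).
\]
Then $|d|$ and $|a/d|$ lie in $[c_*,1]$ in the upper half-plane. Also $d(\infty)=1$, and $d(0)=1$ because $|a|$ is even in $s$.

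An \emph{extension} of $r$ is a pair of functions $f_\pm(\theta)$ on $\{\kappa\ge0\}$ with the following properties. They are smooth away from $\lambda_0$ and supported in $\{\pm(V_0-V)\ge\kappa/2,\ \kappa\le1/2\}$. On the real axis, $f_\pm=r_\pm(t)$ where $\pm(V_0-V)>0$. The functions $f_\pm e^{\mp i\Theta}$ are bounded, and the measure
\[
d\mu=\sum_\pm|e^{\mp i\Theta}\db_\theta f_\pm|\,d\theta_1d\theta_2
\]
satisfies $\int\omega\,d\mu<\infty$. Given an extension, define in the first quadrant of the $\lambda$-plane
\begin{equation}\label{Ndef}
N=\Big(\frac da\,m_+,\ \frac1d\,m_-\Big)(I-W),\qquad W=d^2f_+e^{-i\Theta}E_{21}+(a/d)^2f_-e^{i\Theta}E_{12}.
\end{equation}
Extend $N$ to the plane by $N(-\bar\lambda)=\sigma_3\overline{N(\lambda)}\sigma_3$ and $N(\bar\lambda)=(N(\lambda)^*)^{-1}$.

\begin{lemma}\label{dbar}
For real $\theta$ we have $N\in SU(2)$ and $\Phi_\pm=Ne^{i\Theta\sigma_3/2}C_\pm$, where $C_+=C_-S$ and
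\begin{equation}\label{Cpm}
C_-=d^{-\sigma_3}\quad\text{if }V<V_0,\qquad C_+=(a/d)^{\sigma_3}\quad\text{if }V>V_0 .
\end{equation}
In the plane, $\db N=N\Xi$, where $\Xi=-\db W$ in the first quadrant. The measure $d\varsigma=\pi^{-1}\db N\,dA$ satisfies $|d\varsigma(z)|\lesssim|z|\,d\mu$ in each quadrant, with $\mu$ transported by the reflections, and
\begin{equation}\label{cauchy}
N(\lambda)=G+\int\frac{d\varsigma(z)}{\lambda-z},\qquad 2i\sin\tfrac u4\,\sigma_1=-\int\frac{d\varsigma(z)}z .
\end{equation}
If $|u|\le1$, then
\begin{gather}
|u(t,x)|\lesssim\int d\mu,\qquad |u_x(t,x)|\lesssim\int\big(|k|+|u(t,x)|\,\omega\big)\,d\mu,\label{ubound}\\
\|\omega^{-10}(N-I)\|_{L^1}\lesssim\int\log(2+1/\kappa)\,d\mu.\label{NL1}
\end{gather}
\end{lemma}

\begin{proof}
The relation $\Phi_+=\Phi_-S$ says that, for real $\lambda$,
\[
\Big(\frac{m_+}a-r_+e^{-i\Theta}m_-,\ m_-\Big)=\Phi_-e^{-i\Theta\sigma_3/2},\qquad
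\Big(m_+,\ \frac{m_-}a-r_-e^{i\Theta}m_+\Big)=\Phi_+e^{-i\Theta\sigma_3/2}.
\]
Since $|d|=1$ for $V<V_0$ and $|d|=|a|$ for $V>V_0$, the first assertion follows. Hence $N$ has no jump across the real axis. It is bounded, so the points $0,\pm\lambda_0$ do not contribute to $\db N$.

The first factor in \eqref{Ndef} is holomorphic and $O(1)$ by Lemma~\ref{direct}(1). Also $W\db W=0$, since $f_+$ and $f_-$ have disjoint supports. This gives the formula for $\db N$ and the bound for $\varsigma$. By Lemma~\ref{direct}(2), $N\to G$ along non-real rays. Liouville's theorem gives the first identity in \eqref{cauchy}, and letting $\lambda\to0$ gives the second.

The factors $d$ and $a$ change only the diagonal entries of $M_\infty$ and $M_0$. Comparing first order terms in \eqref{cauchy} at $\infty$ and at $0$, we get
\[
u_x=-\Big(G^{-1}\int d\varsigma-G\int z^{-2}d\varsigma\Big)_{12}.
\]
Since $G=I+O(u)$ and $z-z^{-1}=2k$, the bounds \eqref{ubound} follow. Integrating the Cauchy kernel in \eqref{cauchy} against $\omega^{-10}d\theta$ gives \eqref{NL1}.
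\end{proof}

\subsection{Extensions built from dyadic increments}
The following lemma transfers bounds from the real line to a strip.

\begin{lemma}\label{strip}
Let $0<c_2\ll1$. There is $c_1>0$ with the following property. If $g$ is holomorphic and $|g|\le A$ in $\{|\kappa|\le c_2/t\}$, then for $|\kappa|\le4c_1/t$,
\[
|g(\theta)|\lesssim A^\delta\Big(\frac1\ell\int_{\theta_1-\ell}^{\theta_1+\ell}|g|\Big)^{1-\delta},\qquad \ell=\frac{c_2}{2t\omega}.
\]
\end{lemma}

\begin{proof}
Let $z$ lie on the circle of radius $c\ell$ about $\theta_1$, with $c$ small. In the half-disc of radius $\ell$ that contains $z$, the diameter has harmonic measure at least $1-\delta$, with density at most $1/|\Im z|$. Subharmonicity of $\log|g|$ and Jensen's inequality give
\[
|g(z)|\lesssim A^\delta\Big(|\Im z|^{-1}\int_{\theta_1-\ell}^{\theta_1+\ell}|g|\Big)^{1-\delta}.
\]
This is integrable over the circle, and Cauchy's formula finishes the proof.
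\end{proof}

Suppose $\rho_\pm(s,\cdot)$, $1\le s\le t$, are holomorphic in $\{|\kappa|\le c_2/s\}$. Put $t_j=\min\{2^j,t\}$, where $j\ge0$ runs up to the first index with $t_j=t$. Set $\rho_0=\rho(1)$ and $\rho_j=\rho(t_j)-\rho(t_{j-1})$. On $\{\pm(V_0-V)>0\}$ define
\begin{equation}\label{ext}
f_\pm[\rho]=\chi\Big(\frac\kappa{|V-V_0|}\Big)g_\pm,\qquad g_\pm=\sum_j\chi(t_j\kappa/c_1)\,\rho_{\pm,j}.
\end{equation}
Let $\rho_j^*(\theta_1)$ be the supremum of $|\rho_j|$ over $|\kappa|\le2c_1/t_j$. Let $\rho^*(\theta_1)$ be the largest of the corresponding suprema of $|\rho(t_j)|$. Summation by parts writes $g_\pm$ as a combination of the $\rho_\pm(t_j)$ with non-negative coefficients of sum at most $1$. Hence $|g_\pm|\le\rho^*$.

We use two choices of $V_0$:
\begin{equation}\label{choices}
V_0=-x/t\ \text{ for any }x,\qquad\text{or}\qquad V_0=0\ \text{ for }|x|\le K(t).
\end{equation}
In both cases \eqref{imag} gives $|e^{\mp i\Theta}|\lesssim e^{-t\kappa|V-V_0|/2}$ on the support of $f_\pm$. In the second case this uses $K\kappa-t\kappa^2/4\lesssim1$.

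Only the cutoffs in \eqref{ext} contribute to $\db f_\pm$. We have $|\nabla_\theta\kappa|\lesssim\omega$ and $d\theta_2\simeq d\kappa/\omega$. So $\mu$ is bounded by an \emph{angular part}, carried by $\kappa\simeq|V-V_0|$, and a \emph{horizontal part}, carried by the sets $\kappa\simeq1/t_j$. Their projections to the $\theta_1$-axis have densities bounded by constant multiples of
\begin{equation}\label{dens}
\rho^*e^{-ct(V-V_0)^2}\qquad\text{and}\qquad\sum_j\rho_j^*\,e^{-c(t/t_j)|V-V_0|}.
\end{equation}
Since $dV=\omega^{-2}d\theta_1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{mass}
\int d\mu\lesssim t^{-1/2}\Big(\|\omega^2\rho^*\|_{L^\infty}+\sum_jt_j^{1/2}\|\omega\rho_j^*\|_{L^2}\Big).
\end{equation}
The weight $\log(2+1/\kappa)$ costs at most a factor $\log(2t)$ in this bound.

\section{Setting up the Analysis}

Let $v$ be an even solution of \eqref{veq} with data at $t=1$ supported in $[-R,R]$. Then $v(t)$ is supported in $|x|\le Rt$. Put
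\[
w=\Omega^*v,\qquad \xi=\langle v,Y\rangle,\qquad \xi_\pm=\xi\pm\dot\xi/\sqrt3 .
\]
By Lemma~\ref{wave}, $v=\Omega w+\xi Y$ and
\begin{equation}\label{system}
(\Box+1)w=\mathcal N:=\Omega^*(3Qv^2+v^3),\qquad \dot\xi_\pm=\pm\sqrt3\,\xi_\pm\pm\tfrac1{\sqrt3}\langle Y,3Qv^2+v^3\rangle .
\end{equation}
The terms $\mathcal T_\pm$ in \eqref{twist} vanish on all four-wave resonances, so they can be removed.

\begin{lemma}\label{nf}
There are real quasi-local cubic operators $B_\pm(w,w_t)$, exchanged by the reflection $x\mapsto-x$, such that $(\Box+1)B_\pm=-\mathcal T_\pm(w)$ whenever $(\Box+1)w=0$.
\end{lemma}

\begin{proof}
The symbol of $\mathcal T_\pm$ is
\[
\tau_\pm=\frac{\fm_\pm(k_1)\fm_\pm(k_2)\fm_\pm(k_3)}{\fm_\pm(k_1+k_2+k_3)}-1 .
\]
It vanishes whenever $k_l+k_m=0$ for some $l\ne m$. Write $w=w_1+w_{-1}$ with $w_\iota=\frac12(w-i\iota L_0^{-1/2}w_t)$. Let $B_\pm$ be the sum, over signs $\iota_1,\iota_2,\iota_3$, of the multipliers with symbols $\tau_\pm/\Delta_\iota$ applied to $(w_{\iota_1},w_{\iota_2},w_{\iota_3})$, where
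\[
\Delta_\iota=\Big(\sum_l\iota_l\sqrt{1+k_l^2}\Big)^2-\Big(\sum_lk_l\Big)^2-1 .
\]
Then $B_\pm$ solves the stated equation.

Let $k_l=\sinh y_l$ and $c_{lm}=\cosh\frac{y_l-y_m}2$. The addition formulas give
\[
\Delta_{(1,1,1)}=8c_{12}c_{13}c_{23},\qquad \Delta_{(1,1,-1)}=-2(k_1+k_3)(k_2+k_3)\frac{c_{12}}{c_{13}c_{23}} .
\]
The other signs follow by symmetry. In a small tube the $c_{lm}$ are holomorphic, polynomially bounded, and satisfy $\Re c_{lm}\ge1/2$. So $\tau_\pm/\Delta_\iota$ is holomorphic and polynomially bounded there.
\end{proof}

We now define the even, compactly supported function
\begin{equation}\label{udef}
u=\sqrt6\,\chi\Big(\frac{|x|}{2Rt}\Big)\big(w+\chi_+B_++\chi_-B_-\big),\qquad F=\Box u+\sin u .
\end{equation}
Then
\begin{equation}\label{Fdec}
F=\sqrt6\,\Omega^*(3Qv^2)+F_3+F_5+F_\infty,
\end{equation}
where:
\begin{itemize}
\item $F_3$ is a finite sum of localized operators of degree at least three in $(v,v_t)$;
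\item $F_5$ is bounded by a finite sum of quasi-local operators of degree at least five;
\item $F_\infty$ is bounded by $e^{-ct}$ times powers of a fixed Sobolev norm of $(v,v_t)$.
\end{itemize}
Indeed, $v^3-(\Omega w)^3$ is localized, and so are the terms in which a derivative falls on $\chi_\pm$. By \eqref{twist} and Lemma~\ref{nf}, the only non-localized cubic term in $(\Box+1)u$ is $\sqrt6\,w^3$. It cancels the cubic term of $\sin u-u$. The other terms of $(\Box+1)B_\pm$ contain $\mathcal N$ or $\partial_t\mathcal N$ as an argument, and the quadratic part of $\mathcal N$ is localized. Finally, the cutoff in \eqref{udef} acts only at distance at least $t$ from the support of $v$.

From now on $S,a,r$ denote the scattering data of this function $u$. We split
\[
F^\loc=\mathbf 1_{|x|\le K(t)}F,\qquad F^\far=F-F^\loc .
\]

\section{Bootstrap Setup and Proof of Theorem~\ref{main}}

\subsection{The bootstrap proposition}
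Let $v$ have data $(v_0+hZ,v_1)$ with $|h|\lesssim\eps$. We assume that for $1\le t\le T$ and $\max\{1,t/2\}\le t'\le t$,
\begin{align}
|\xi_+(t)|&\le\eps t^{-1+2\delta},\label{H0}\\
\|v(t)\|_{L^\infty}&\le\eps_1t^{-1/2+\delta},\label{H1}\\
\inf_{\Im\lambda\ge0}|a(t,\lambda)|&\ge c_*,\label{H2}\\
\|\omega(r_\pm(t)-r_\pm(t'))\|_{L^2}&\le\eps_1t^{-1/2+\delta}.\label{H3}
\end{align}
These four assumptions, and this range of $t'$, are in force in the rest of the paper. We allow $T=\infty$.

\begin{proposition}\label{boot}
The bounds \eqref{H1} and \eqref{H3} hold with $\eps_1/2$ in place of $\eps_1$, and \eqref{H2} holds with $2c_*$ in place of $c_*$. Moreover,
\begin{equation}\label{sharp}
\|v(t)\|_{L^\infty}\lesssim\min\{1,\eps_2\log(2t)\}\,t^{-1/2},\qquad 1\le t\le T .
\end{equation}
\end{proposition}

The proof occupies Sections~\ref{sec:local}--\ref{sec:end}. We first collect consequences of the assumptions.

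\begin{corollary}\label{cons}
The following hold on $[1,T]$.
\begin{enumerate}
\item $|\xi|+|\dot\xi|\lesssim\eps t^{-1+2\delta}$ and $\|(v,v_t)\|_{H^1\times L^2}\lesssim\eps$. For $i\le n/2$,
\[
\|(v,v_t)\|_{H^i}\lesssim\eps_2t^{(2i+2)\delta}.
\]
For $i$ up to any fixed absolute constant, $\|\partial_x^i(v,v_t)\|_{L^\infty}\lesssim\eps_1t^{-1/2+}$.
\item $|F^\loc|\lesssim\eps_2t^{-1+}$ and $|F^\far|\lesssim\eps_2t^{-5/2+}$.
\item In the strip $|\kappa|\le c_2/t$, with $c_2$ small,
\[
|r(t)|\lesssim\min\{1,\eps_2t^{0+}\},\qquad |\partial_tr|\lesssim\|F\|_{L^1_x}.
\]
For $\omega\ge K(t)$ and $|\kappa|\le2c_1/t$ we have $|r(t)|\lesssim\eps_2(t\omega)^{-50}$.
\item For either choice in \eqref{choices}, $\|\omega^{-10}(N-I)\|_{L^1}\lesssim\eps_1t^{-1/2+}$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The bound for $\xi_-$ follows from \eqref{system} and \eqref{H1}. For even $v$ we have $\langle Lv,v\rangle\ge c\|v\|_{H^1}^2-C\xi^2$. So conservation of energy gives the $H^1\times L^2$ bound.

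For higher derivatives let $f=\partial_x^iv$, and put
\[
E_i=\sup_{[1,t]}\|(f,f_t)\|_{H^1\times L^2},\qquad I_i^2=\int_1^t\!\!\int\frac{f_t^2+f_x^2}{1+x^2}.
\]
Put also $E_{-1}=\sup_{[1,t]}\|v\|_{L^2}$ and $I_{-1}^2=\int_1^t\int(1+x^2)^{-1}v^2$. By \eqref{H1}, $I_{-1}\lesssim\eps_1t^\delta$. Multiplying the equation for $f$ by $f_t$ and by $\arctan(x)f_x$ gives
\[
E_i^2+I_i^2\lesssim\eps^2+I_{i-1}^2+\int_1^t\!\!\int(|f_t|+|f_x|)\,\big|\partial_x^i(3Q^2v+3Qv^2+v^3)\big| .
\]
By Moser's estimates and \eqref{H1}, the last term is at most a constant times
\[
I_i\sum_{j<i}I_j+t^{2\delta}E_iE_{i-1}.
\]
Induction gives $E_i+I_i\lesssim\eps_1t^{(2i+3)\delta}$ for $i\le n$. Interpolating with the $L^2$ bound yields the stated $H^i$ bound.

Interpolating this with \eqref{H1}, for $n\gg1/\delta$, gives the pointwise bounds for $\partial_x^iv$, and hence for $v_{tt}$. Taylor's formula on unit time intervals gives the bound for $v_t$. One more interpolation gives it for $\partial_x^iv_t$.

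(2) This follows from (1) and \eqref{Fdec}. The localized terms are $O(\eps_2t^{-100})$ for $|x|\ge K$.

(3) By Lemma~\ref{direct}(1) and Cauchy's estimate, $|\partial_\theta a|\lesssim t\omega$ for $|\kappa|\le1/(2t)$. So $|a|\ge c_*/2$ in the stated strip. The first two bounds now follow from Lemma~\ref{direct}(1), the last claim of Lemma~\ref{direct}(4), \eqref{rdot} and (2).

By (1) and quasi-locality, Lemma~\ref{direct}(4) applies with $A=\eps_2t^{C\delta}$, $B=Ct^{C\delta}$ and $n'\simeq n$. Choose $C_0=2C$ and $n\gg1/\delta$. Then $|b|\lesssim\eps_2(t\omega)^{-100}$ for real $\theta$ with $\omega\ge K/2$. For bounded $t$ and $\omega$ this is already implied by the first bound. Lemma~\ref{strip} gives the last claim.

(4) Use the extension $f[r]$. By (3), $\omega^2r^*\lesssim\eps_2t^{0+}$. By \eqref{H3}, (3) and Lemma~\ref{strip}, $\|\omega r_j^*\|_{L^2}\lesssim\eps_1t_j^{-1/2+}$. Now apply \eqref{mass} and \eqref{NL1}.
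\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Let $I$ be the interval of those $h$ for which $|\xi_+(1)|\le\eps$. For $h\in I$ we have $|h|\lesssim\eps$. At $t=1$ the assumptions \eqref{H1}--\eqref{H3} hold strictly, by Lemma~\ref{direct}(4) and the maximum principle. By Proposition~\ref{boot} and continuity, the solution exists and satisfies them as long as \eqref{H0} holds.

If equality is reached in \eqref{H0}, then \eqref{system} and $\eps_1^2\ll\eps$ show that $|\xi_+|$ is strictly increasing at that time. So the exit is transversal. Suppose every $h\in I$ led to an exit. Then the sign of $\xi_+$ at the exit time would be a continuous function on $I$ with opposite values at the endpoints, which is impossible. Hence there is $h\in I$ with $T=\infty$.

For this $h$, part (2) of the theorem follows from \eqref{sharp} and Corollary~\ref{cons}(1). Part (3) follows from \eqref{vlocal} and Proposition~\ref{threshold} below. Shifting time back changes only the argument of $\fh$.

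It remains to prove uniqueness. Let $\tilde v$ be the difference of two solutions that stay in the $\eta_0$-neighborhood of $Q$. Let $\tilde\xi_\pm$ be its discrete components, and let $\mathcal E$ be the sum of $\tilde\xi_-^2$ and the linear energy of its continuous component. Then
\[
\frac{d}{dt}\mathcal E\le C\eta_0(\mathcal E+\tilde\xi_+^2),\qquad
\frac d{dt}\tilde\xi_+^2\ge2\sqrt3\,\tilde\xi_+^2-C\eta_0(\mathcal E+\tilde\xi_+^2).
\]
If the data differ by a multiple of $(Z,0)$, then initially $\mathcal E\le C_Z\tilde\xi_+^2$. For small $\eta_0$ this inequality persists and $|\tilde\xi_+|$ grows exponentially. So the multiple is zero. \qed

\section{Improved Local Decay}\label{sec:local}

\subsection{Smoothing estimates}
The next lemma plays the role of the local smoothing estimates in \cite{Li25}. We call $\mathsf p(s,x,\theta)$ a \emph{squared eigenfunction} if it is a product of two entries in the same row of $\Phi_+$, or of $\Phi_-$, multiplied by a smooth function of $S$ on $\{|a|\ge c_*\}$. The integrands in \eqref{Sdot} and \eqref{rdot} are $F$ times sums of squared eigenfunctions.

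\begin{lemma}\label{smooth}
Let $\mathsf p$ be a squared eigenfunction.
\begin{enumerate}
\item The function $\mathcal I=\int_{t'}^t\int F^\far\mathsf p\,dx\,ds$ satisfies
\[
\|\mathcal I\|_{L^\infty}\lesssim\eps_2t^{-1/2+},\qquad \|\omega^{-10}\mathcal I\|_{L^1}\lesssim\eps_2t^{-1+}.
\]
\item If $|H(s,x)|\le A\,\mathbf 1_{|x|\le K(s)}$, then $\mathcal I=\int_{t'}^t\int H\mathsf p\,dx\,ds$ satisfies
\[
\|\mathcal I\|_{L^\infty}\lesssim At^{1+},\qquad \|\omega^{-10}\mathcal I\|_{L^1}\lesssim At^{1/2+}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The $L^\infty$ bounds hold because $|\mathsf p|\lesssim1$. For the $L^1$ bounds use Lemma~\ref{dbar}, with $V_0=-x/s$ in (1) and $V_0=0$ in (2). By Corollary~\ref{cons}(4), replacing $N$ by $I$ costs $t^{-1/2+}$ times the $L^1_{s,x}$ norm of the source. This is acceptable in both cases. After the replacement $\mathsf p=e^{\pm i\Theta}\mathsf c$, where $\mathsf c$ is a smooth function of $S$ and $d$.

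(1) Fix $s$ and $\theta$. The set $|x+sV|\le1$ contributes $O(\eps_2t^{-5/2+})$ to the $x$-integral. Off this set, $|\theta-\log\lambda_0|\gtrsim1/t$. The function $\mathsf c$ depends on $x$ only through $\lambda_0$, and
\[
|\partial_{\lambda_0}\log d|\lesssim\frac{\big|\log|a(\lambda_0)|\big|}{|\lambda_0-\lambda|}.
\]
Also $\log|a|$ is bounded in $L^1\cap L^\infty$, by \eqref{H2} and \eqref{H3}. So $\mathsf c$ has total variation $O(\log2t)$ in $x$ on each of the two remaining half-lines. We now use the Carleson--Hunt theorem \cite{Hunt}:
\[
\Big\|\sup_{I}\Big|\int_Ig(x)e^{ikx}dx\Big|\,\Big\|_{L^2(dk)}\lesssim\|g\|_{L^2},
\]
where the supremum is over intervals. After a summation by parts, it bounds the $x$-integral in $L^2$ by $\log(2t)\|F^\far(s)\|_{L^2}\lesssim\eps_2t^{-2+}$. Integrating in $s$ proves (1).

(2) By \eqref{H3} and the $L^2$ boundedness of the Cauchy transform, the functions $a$, $b$ and $d$ change by $O(t^{-1/2+})$ in $L^2(d\lambda)$ as $s$ ranges over $[t',t]$. So we may replace $\mathsf c(s)$ by $\mathsf c(t)$. For each $x$, Plancherel's theorem in $s$ gives
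\[
\Big\|\int_{t'}^tH(s,x)e^{\pm i\omega s}ds\Big\|_{L^2(|k|d\theta)}\lesssim At^{1/2}.
\]
Use the Cauchy--Schwarz inequality for $|\theta|\ge1/t$ and the $L^\infty$ bound for $|\theta|\le1/t$. Then integrate in $x$.
\end{proof}

\subsection{The radiation near the soliton}
Let $\alpha=\frac3{\sqrt6}\,\Omega^*(Q\varphi^2)$. This function decays exponentially.

\begin{proposition}\label{local}
For $|x|\le K(t)$,
\begin{gather}
|u_x|+|u(t,x)-u(t,0)|+|u_{tt}+u|\lesssim\eps_2t^{-1+},\label{improved}\\
F(t,x)=\alpha(x)u(t,0)^2+O(\eps_2t^{-3/2+}).\label{Floc}
\end{gather}
Moreover, there is an extension $f^c$ with $V_0=0$ whose measure $\mu$ satisfies
\begin{equation}\label{causal}
\int\omega\,d\mu\lesssim\eps_2t^{-1/2+},\qquad \int|k|\,d\mu\lesssim\eps_2t^{-1+}.
\end{equation}
The restriction $\mu_J$ of $\mu$ to $\frac34\le\theta_1\le2$ is carried by $\kappa\gtrsim1/t$, and
\begin{equation}\label{muJ}
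\sup_{\theta\in J}\int\frac{d\mu_J(\theta')}{|\theta-\theta'|}\lesssim\eps_2t^{-1/2+}.
\end{equation}
\end{proposition}

\begin{proof}
Write $r=r^\loc+r^\far$. Here $r^\loc(1)=0$, and $\partial_tr^\loc$ is given by \eqref{rdot} with $F^\loc$ in place of $F$.

\emph{The localized source.} Formula \eqref{rdot} holds in the whole upper half-plane, where $|m_\pm|\le1$ and $|a|\ge c_*$. By \eqref{imag}, for $\pm V<0$, $0\le\kappa\le2/K$ and $|x|\le K$,
\begin{equation}\label{retard}
|e^{\mp i\Theta}r_\pm^\loc(t)|\lesssim\eps_2\int_1^te^{-(t-s)\kappa|V|}s^{-1+}\,ds .
\end{equation}
So this part needs no cutoff at height $1/t$. We put
\[
f^\loc_\pm=\chi(\kappa/|V|)\,\chi(K\kappa)\,r_\pm^\loc(t)\quad\text{on }\pm V<0,
\]
and
\[
f^c=\chi(\omega/K)\big(f^\loc+f[r^\far]\big)+\big(1-\chi(\omega/K)\big)f[r].
\]
On $\omega\le2K$, powers of $\omega$ cost only $t^{0+}$.

By \eqref{retard}, the cutoff $\chi(\kappa/|V|)$ in $f^\loc$ contributes to $\int|k|^i\,d\mu$, $i=0,1$, at most
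\[
\eps_2t^{0+}\int_1^t\!\int_{-1}^1|V|^ie^{-(t-s)V^2}dV\,\frac{ds}s\lesssim\eps_2t^{-(1+i)/2+}.
\]
The cutoff $\chi(K\kappa)$ acts where $\kappa|V|\gtrsim K^{-2}$. It contributes $O(\eps_2t^{-1+})$.

\emph{The remaining source.} By \eqref{rdot} and Lemmas~\ref{smooth}(1) and~\ref{strip}, the increments of $\rho=r^\far$ satisfy
\[
\rho^*\lesssim\eps_2,\qquad\rho_j^*\lesssim\eps_2t_j^{-1/2+},\qquad\|\rho_j^*\|_{L^1(\omega\le2K)}\lesssim\eps_2t_j^{-1}t^{0+}.
\]
Insert these in \eqref{dens}. For the first bound in \eqref{causal} use the pointwise bounds. For the second use the $L^1$ bound and $|V|e^{-c(t/t_j)|V|}\lesssim t_j/t$.

On $\omega\ge K$, the contribution of $f[r]$ is $O(\eps_2t^{-10})$, by \eqref{dens} and Corollary~\ref{cons}(3). The derivative of $\chi(\omega/K)$ is supported where $|V|\simeq1$. Integrating \eqref{retard} and $e^{-ct\kappa}$ in $\kappa$ shows that it contributes $O(\eps_2t^{-1+})$. This proves \eqref{causal}.

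For $\frac34\le\theta_1\le2$, only the cutoffs at heights $\kappa\simeq1/K$ and $\kappa\simeq1/t_j$ act. So the left side of \eqref{muJ} is at most a constant times
\[
\eps_2t^{-1+}+\log(2t)\sum_j\eps_2t_j^{-1/2+}e^{-ct/t_j}\lesssim\eps_2t^{-1/2+}.
\]

\emph{Conclusion.} By \eqref{ubound} and \eqref{causal}, $|u_x|\lesssim\eps_2t^{-1+}$ for $|x|\le K$. Integration gives the bound for $u(t,x)-u(t,0)$. Interpolation with the high Sobolev norms gives the same bound for $u_{xx}$, and the equation gives it for $u_{tt}+u$.

Since $w=u/\sqrt6+O(\eps_2t^{-3/2+})$, Lemma~\ref{wave} and the bound for $\xi$ yield
\begin{equation}\label{vlocal}
v(t,x)=\tfrac1{\sqrt6}\,\varphi(x)u(t,0)+O(\eps_2t^{-1+}),\qquad|x|\le K/2 .
\end{equation}
Inserting this in \eqref{Fdec} and using \eqref{Ombound} proves \eqref{Floc}.
\end{proof}

\section{Pointwise Estimates for the Profile}\label{sec:profile}

\subsection{Non-resonant frequencies}
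Away from $\omega=2$ we can integrate by parts in time.

\begin{proposition}\label{nonres}
On the set $\{\theta\in\R:|\theta|\notin J\}$,
\[
\|\omega^2(r(t)-r(t'))\|_{L^\infty}\lesssim\eps_2t^{-1/2+},\qquad\|\omega^2(r(t)-r(t'))\|_{L^1}\lesssim\eps_2t^{-1+}.
\]
\end{proposition}

\begin{proof}
By Corollary~\ref{cons}(3) we may assume $\omega\le K$. By \eqref{Floc} and Lemma~\ref{smooth}, it suffices to consider the source $\alpha(x)u(s,0)^2$ in \eqref{rdot}, for $|x|\le K(t')$.

Set $\fz=\frac12e^{-is}(u-iu_t)(s,0)$. Then $u(s,0)=\fz e^{is}+\bar\fz e^{-is}$. By Corollary~\ref{cons}(1) and \eqref{improved},
\[
|\fz|\lesssim\eps_1t^{-1/2+},\qquad|\dot\fz|\lesssim\eps_1t^{-1+}.
\]
So $u(s,0)^2$ is a sum of terms $q(s)e^{ijs}$ with
\[
j\in\{0,\pm2\},\qquad|q|\lesssim\eps_2t^{-1+},\qquad|\dot q|\lesssim\eps_2t^{-3/2+}.
\]

Let $\psi=(\psi_1,\psi_2)$ be $\psi_+$ or $\psi_-$. By Lemma~\ref{direct}(3) and \eqref{improved},
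\begin{align*}
\partial_s\psi_1^2&=i\omega\psi_1^2-\tfrac k2u(s,0)\psi_1\psi_2+O(t^{-1+}),\\
\partial_s\psi_2^2&=-i\omega\psi_2^2+\tfrac k2u(s,0)\psi_1\psi_2+O(t^{-1+}).
\end{align*}
Also $\partial_s(\psi_1\psi_2)=O(t^{-1/2+})$ and $\partial_sa=O(t^{-1+})$. One integration by parts gives
\[
i(j+\omega)\int_{t'}^tqe^{ijs}\frac{\psi_1^2}{a^2}\,ds
=-\int_{t'}^t\dot qe^{ijs}\frac{\psi_1^2}{a^2}\,ds+\frac k2\int_{t'}^tqe^{ijs}u(s,0)\frac{\psi_1\psi_2}{a^2}\,ds+O(\eps_2t^{-1+}).
\]
There is a similar identity for $\psi_2^2$, with $j-\omega$ in place of $j+\omega$. On our set $|j\pm\omega|\gtrsim1$.

The first integral on the right is covered by Lemma~\ref{smooth}(2). In the second, $qe^{ijs}u(s,0)$ is a sum of terms $\tilde qe^{ij's}$ with $j'$ odd, $|\tilde q|\lesssim\eps_2t^{-3/2+}$ and $|\partial_s\tilde q|\lesssim\eps_2t^{-2+}$. Another integration by parts bounds it pointwise by $\eps_2t^{-1+}$.
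\end{proof}

\subsection{The threshold oscillation}
Define
\[
\fr_\pm=r_\pm(T,\theta=0),\qquad\nu=-\frac1{2\pi}\log(1+|\fr_\pm|^2),\qquad\vartheta(t)=t+\nu\log t .
\]
By Proposition~\ref{nonres}, $|\fr_\pm|\lesssim\eps_2$. If $T=\infty$, values at time $T$ are understood as limits. They exist by Proposition~\ref{nonres} and \eqref{H3}.

\begin{proposition}\label{threshold}
There are $\fh\in\mathbb C$ and matrices $A_\pm=O(\eps_2)$, independent of $(t,x)$, with the following properties. First,
\begin{equation}\label{detune}
|\fh|^2\le C_1|\nu|
\end{equation}
with an absolute constant $C_1$ that does not depend on $c_*$. Second, for $|x|\le K$,
\begin{equation}\label{uasym}
u(t,x)=t^{-1/2}\big(\fh e^{i\vartheta}+\bar\fh e^{-i\vartheta}\big)+O(\eps_2t^{-3/5}).
\end{equation}
Third, for $|x|\le K$, $V_0=0$ and $\theta\in J$,
\begin{equation}\label{Nasym}
G^{-1}N=I+t^{-1/2}\sum_\pm\frac{e^{\pm i\vartheta\sigma_3/2}A_\pm e^{\mp i\vartheta\sigma_3/2}}{\lambda\mp1}+N^{\rm err},
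\end{equation}
where $\|N^{\rm err}\|_{L^\infty(J)}\lesssim t^{-1/2+}$ and $\|N^{\rm err}\|_{L^2(J)}\lesssim t^{-3/5}$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} (The extension) We use $\eta f[r]+(1-\eta)f^c$, with $\eta=\chi(4|\theta_1|)$. By Proposition~\ref{nonres} and Lemma~\ref{strip}, on $|\theta_1|\le\frac12$,
\begin{equation}\label{incr0}
r^*\lesssim\eps_2,\qquad r_j^*\lesssim\eps_2t_j^{-1/2+},\qquad\|r_j^*\|_{L^1}\lesssim\eps_2t_j^{-1+}.
\end{equation}
The derivative of $\eta$ contributes $O(\eps_2t^{-1+})$ to $\mu$, as in the proof of \eqref{causal}. By \eqref{dens}, \eqref{causal} and \eqref{incr0}, we again have
\begin{equation}\label{kmom}
\int|k|\,d\mu\lesssim\eps_2t^{-1+}.
\end{equation}

\textbf{Step 2.} (Behavior at $\lambda=1$) Cauchy's estimate and \eqref{incr0} give
\[
|r_\pm(t_j,\theta)-\fr_\pm|\lesssim\eps_2\big(|\theta|t_j^{1/2+}+t_j^{-1/2+}\big)
\]
for $|\theta_1|\le\frac12$ and $|\kappa|\le2c_1/t_j$. At height $\kappa$, the function $g_\pm$ in \eqref{ext} involves only the $r_\pm(t_j)$ with $t_j\simeq\min\{t,1/\kappa\}$. Hence, where $\kappa\simeq|V|$,
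\[
|g_\pm-\fr_\pm|\lesssim\eps_2(|\theta|^{1/3}+t^{-1/3}).
\]

In the same way, $\log|a(T,\cdot)|$ is H\"older continuous of order $\frac13$ at $\lambda=1$, where it equals $\pi\nu$. The difference $\log|a(t)|-\log|a(T)|$ is $O(t^{-1/2+})$, uniformly near $\lambda=1$ and in $L^2$. So there are real numbers $\beta,\beta'$, independent of $t$, such that for $\kappa\simeq|V|$,
\begin{align*}
d&=e^{i\beta}(1-\lambda)^{i\nu}(1+O(\mathsf e)),\qquad a/d=e^{i\beta'}(\lambda-1)^{-i\nu}(1+O(\mathsf e)),\\
\mathsf e&=|\theta|^{1/4}+t^{-1/3}\big|\log|\theta|\big| .
\end{align*}
Finally, $\Theta=t+\frac t2(\lambda-1)^2+O(t|\theta|^3+K|\theta|)$.

\textbf{Step 3.} (Rescaling) Put $\zeta=t^{1/2}(\lambda-1)$ and
\[
\tilde N(\zeta)=e^{-i\vartheta\sigma_3/2}G^{-1}Ne^{i\vartheta\sigma_3/2}.
\]
Then $|\tilde N|\lesssim t^{0+}$. With $\mathcal C[g](\zeta)=\pi^{-1}\int g(\zeta')(\zeta-\zeta')^{-1}dA(\zeta')$, formula \eqref{cauchy} becomes
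\[
\tilde N=I+\mathcal C[\tilde N\Xi_0]+\mathcal C[\tilde N\Xi_1].
\]
Here $\Xi_0+\Xi_1$ is the rescaled and conjugated matrix $\Xi$. For $\Im\zeta>0$ we take
\[
\Xi_0=-\db\Big[\chi\Big(\frac{\Im\zeta}{|\Re\zeta|}\Big)\Big]\times
\begin{cases}\fr_+e^{2i\beta}(-\zeta)^{2i\nu}e^{-i\zeta^2/2}E_{21},&\Re\zeta<0,\\
\fr_-e^{2i\beta'}\zeta^{-2i\nu}e^{i\zeta^2/2}E_{12},&\Re\zeta>0,\end{cases}
\]
and we set $\Xi_0(\bar\zeta)=-\Xi_0(\zeta)^*$. Thus $\Xi_0$ is independent of $(t,x)$. With absolute constants,
\[
|\Xi_0|\le C|\fr_\pm|\,|\zeta|^{-1}e^{-c|\zeta|^2}.
\]

We claim that
\begin{equation}\label{Xi1}
\int|\zeta|^{-1/2}|\Xi_1|\,dA+\int_{|\lambda-1|\le1/2}|\Xi_1|\,dA\lesssim\eps_2t^{-1/8}.
\end{equation}
For the angular part near $\lambda=1$ this follows from Step~2. By \eqref{dens} and \eqref{incr0}, the horizontal part near $\lambda=1$ contributes to the two integrals at most constant multiples of
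\[
\eps_2t^{1/4}\sum_jt_j^{-1/2+}(t_j/t)^{1/2}\lesssim\eps_2t^{-1/4+},\qquad
\eps_2t^{1/2}\sum_j\min\{t_j^{-1+},t_j^{1/2+}/t\}\lesssim\eps_2t^{-1/6+}.
\]
The mirror image near $\lambda=-1$ has mass $O(\eps_2)$ and lies at $|\zeta|\simeq t^{1/2}$. So it contributes $O(\eps_2t^{-1/4})$ to the first integral. The rest is controlled by \eqref{kmom}. This proves \eqref{Xi1}.

\textbf{Step 4.} (The model problem) Let $\mathcal Y$ be $L^1$ with the weight $(1+|\zeta|^{-1/2})|\zeta|^{-1}e^{-c|\zeta|^2}$. Fubini's theorem gives
\[
\|\mathcal C[g]\|_{\mathcal Y}\le C\int|\zeta|^{-1/2}|g|\,dA .
\]
So the operator $\tilde N\mapsto\mathcal C[\tilde N\Xi_0]$ has norm $O(|\fr_\pm|)$ on $\mathcal Y$. The equation $N_0=I+\mathcal C[N_0\Xi_0]$ therefore has a unique solution in $\mathcal Y$. By \eqref{Xi1}, $\|\tilde N-N_0\|_{\mathcal Y}\lesssim t^{-1/8+}$. Put
\[
A_+=\pi^{-1}\int N_0\Xi_0\,dA,\qquad A_-=-\sigma_3\overline{A_+}\sigma_3 .
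\]
Then $|A_+|\le C|\fr_\pm|$ with an absolute constant, and
\[
G^{-1}\int_{|z\mp1|\le1/2}d\varsigma=t^{-1/2}e^{\pm i\vartheta\sigma_3/2}A_\pm e^{\mp i\vartheta\sigma_3/2}+O(\eps_2t^{-5/8+}).
\]

Insert this in \eqref{cauchy}. By \eqref{kmom}, we may replace $z$ by $\pm1$ in the kernels near these points. The second identity in \eqref{cauchy} then gives \eqref{uasym} with $\fh=2i(A_+)_{12}$. Since $|\nu|\ge|\fr_\pm|^2/7$, we obtain \eqref{detune}.

The first identity gives \eqref{Nasym}, except for the contribution of $\mu_J$ and its reflection in the real axis. This contribution is $O(t^{-1/2+})$ in $L^\infty(J)$ by \eqref{muJ}. It is $O(t^{-1+})$ in $L^1(J)$ by \eqref{causal}, since $\kappa\gtrsim1/t$ on the support of $\mu_J$. Hence it is $O(t^{-3/4+})$ in $L^2(J)$.
\end{proof}

\subsection{Resonant frequencies}
We now fix
\[
c_*=\tfrac14\big(1+C_1^2\|\alpha\|_{L^1}^2\big)^{-1/2}.
\]

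\begin{proposition}\label{resonant}
We have $\|F(t)\|_{L^1}\lesssim\eps_2/t$. For $|\theta|\in J$ we have $|a(t,\theta)|\ge2c_*$, formula \eqref{rabi} holds, and
\begin{equation}\label{incrJ}
|r(t)-r(t')|\lesssim\frac{\eps_2}{1+t|\omega-2|}+\eps_2e(\theta),\qquad\|e\|_{L^\infty}\lesssim t^{-1/10+},\quad\|e\|_{L^2}\lesssim t^{-3/5+}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{parity} we may take $\theta\in J$. Let $u_{\rm as}(t)$ be the main term in \eqref{uasym}. By \eqref{Floc},
\[
F=\alpha u_{\rm as}^2+H\quad\text{for }|x|\le K,\qquad|H|\lesssim\eps_2t^{-11/10}.
\]
This proves the bound for $\|F\|_{L^1}$. Hence $|\partial_tS|\lesssim1/t$.

Take $V_0=0$. On $J$ we have $\Phi_+=Ne^{i\Theta\sigma_3/2}\mathsf c^{\sigma_3}$ by \eqref{Cpm}, where
\[
\mathsf c(t,\theta)=\frac ad=\exp\Big(\frac1{\pi i}\int_{-1}^1\frac{\log|a(t,s)|}{s-\lambda}\,ds\Big).
\]
The kernel is bounded for $\theta\in J$. Therefore $|\mathsf c|=1$ and $|\partial_t\mathsf c|\lesssim1/t$. By \eqref{H3}, also $|\mathsf c(t)-\mathsf c(T)|\lesssim t^{-1/2+}$.

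\textbf{Step 1.} (The equation for $S$) Since $G$ commutes with $\sigma_1$, we may insert \eqref{Nasym} in \eqref{Sdot}. We obtain
\[
\partial_tS=S(\Gamma_1+\Gamma_2+\Gamma_3).
\]
Here $\Gamma_1$ comes from the source $\alpha u_{\rm as}^2$, integrated over $\R$, and from the terms of order $1$ and $t^{-1/2}$ in $N^{-1}\sigma_1N$. It is a finite sum of terms
\begin{equation}\label{explicit}
t^{-p}\,\mathsf c^{2l}e^{i(j\vartheta+l\omega t)}C_{p,j,l}(\theta),\qquad|C_{p,j,l}|\lesssim\eps_2^2 .
\end{equation}
The terms with $l=\pm1$ have $j\in\{0,\pm2\}$ and $p\in\{1,\frac32\}$. The terms with $l=0$ arise from the off-diagonal entries of $A_\pm$, so they have $j$ odd and $p=\frac32$. In all cases $|j+l\omega|\gtrsim|\omega-2|$.

The matrix $\Gamma_2$ collects the other contributions of $\alpha u_{\rm as}^2$. It satisfies
\[
|\Gamma_2|\lesssim\eps_2t^{-3/2+},\qquad\|\Gamma_2\|_{L^2(J)}\lesssim\eps_2t^{-8/5+}.
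\]
The matrix $\Gamma_3$ comes from $H$ and $F^\far$, and $|\Gamma_3|\lesssim\eps_2t^{-11/10+}$.

\textbf{Step 2.} (Increments) One integration by parts in each term \eqref{explicit} gives
\[
\Big|\int_{t'}^tS\Gamma_1\,ds\Big|\lesssim\frac{\eps_2}{1+t|\omega-2|}.
\]
The contribution of $\Gamma_2$ has the size allowed for $e$. So has that of $F^\far$, by Lemma~\ref{smooth}(1) and interpolation.

For $H$ we repeat the proof of Lemma~\ref{smooth}(2) in $L^2(J)$. This is possible because $\|N-I\|_{L^\infty(J)}\lesssim t^{-1/2+}$ and $|k|\simeq1$ on $J$. It gives the bound $\eps_2t^{-11/10}t^{1/2+}$. Since $r_\pm$ are smooth functions of $S$, this proves \eqref{incrJ}.

\textbf{Step 3.} (Saturation) Fix $\theta\in J$. Put $\Delta=\omega-2$ and
\[
\gamma=-\tfrac i4\,\mathsf c(T,\theta)^2\,\bar\fh^2\int\alpha(x)e^{ikx}dx,\qquad
\Gamma_0=\begin{pmatrix}0&-\bar\gamma\\ \gamma&0\end{pmatrix}.
\]
Replace $\mathsf c(t)$ by $\mathsf c(T)$ in $\Gamma_1$. Up to terms whose norm has time integral $O(\eps_2)$, the matrix $\Gamma_1+\Gamma_2+\Gamma_3$ is the sum of
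\[
\Gamma_{\rm res}=\frac1t\begin{pmatrix}0&-\bar\gamma e^{-i\Delta t}t^{2i\nu}\\ \gamma e^{i\Delta t}t^{-2i\nu}&0\end{pmatrix}
\]
and of terms \eqref{explicit} with $p=1$ and $|j+l\omega|\gtrsim1$. The latter have a primitive $P=O(\eps_2/t)$.

Let $U$ be the unitary solution of $\partial_tU=U\Gamma_{\rm res}$, $U(1)=I$. The derivative of $S(I-P)U^{-1}$ has time integral $O(\eps_2)$. Since $S(1)=I+O(\eps)$, we get
\[
S(t)=U(t)+O(\eps_2).
\]

For $t\le1/|\Delta|$, replacing $e^{\pm i\Delta t}$ by $1$ changes $U$ by $O(|\gamma|)$. For $t\ge1/|\Delta|$, an integration by parts shows that $U$ changes by $O(|\gamma|)$ in total. With $\Delta=0$ the equation is solved by
\[
U_0=e^{s(\Gamma_0+i\nu\sigma_3)}e^{-i\nu s\sigma_3},\qquad s=\log t .
\]
Thus $S(t)=U_0+O(\eps_2)$, where $U_0$ is evaluated at $s=\log\min\{t,1/|\Delta|\}$. This gives \eqref{rabi}.

If $\gamma=0$, then $U_0=I$. Otherwise \eqref{detune} gives $|\gamma|\le C_1\|\alpha\|_{L^1}|\nu|$, and so
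\[
|(U_0)_{11}|\ge\frac{|\nu|}{\sqrt{\nu^2+|\gamma|^2}}\ge4c_* .
\]
In both cases $|a|\ge4c_*-O(\eps_2)\ge2c_*$.
\end{proof}

\section{Proof of Proposition~\ref{boot}}\label{sec:end}

\emph{The lower bound for $a$.} Summing Proposition~\ref{nonres} over dyadic intervals gives $|r|\lesssim\eps_2$ for real $\theta$ with $|\theta|\notin J$. Together with Proposition~\ref{resonant}, this shows that $|a|\ge2c_*$ on the real line. By \eqref{H2}, $a$ has no zeros in the upper half-plane. The minimum principle gives $|a|\ge2c_*$ there.

\emph{The increments.} Propositions~\ref{nonres} and~\ref{resonant} give
\[
\|\omega(r(t)-r(t'))\|_{L^2}\lesssim\eps_2t^{-1/2}.
\]
Since $\eps_2=M^{-1/2}\eps_1$, this improves \eqref{H3} when $M$ is large.

\emph{The decay.} Use the extension $f[r]$ with $V_0=-x/t$. Since $\|F\|_{L^1}\lesssim\eps_2/t$, each increment $r_j$ is $O(\eps_2)$ in the strip $|\kappa|\le c_2/t_j$. Propositions~\ref{nonres} and~\ref{resonant}, Lemma~\ref{strip} and Corollary~\ref{cons}(3) then give
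\[
r_j^*\lesssim\eps_2\frac{\mathbf 1_{\omega\le3}}{(1+t_j|\omega-2|)^{3/4}}+\eps_2e_j,\qquad
\|\omega^2e_j\|_{L^\infty}\lesssim t_j^{-1/20},\quad\|\omega e_j\|_{L^2}\lesssim t_j^{-11/20}.
\]
Summing in $j$, and using $|r|\lesssim1$ for $\omega\le3$, we obtain
\[
\omega^2r^*\lesssim\min\{1,\eps_2\log(2t)\}.
\]
So the angular part of $\mu$ has mass at most a constant times the right side of \eqref{sharp}.

By \eqref{mass}, the terms $e_j$ contribute $O(\eps_2t^{-1/2})$ to the horizontal part. By \eqref{dens}, the remaining terms contribute at most a constant times
\[
\eps_2\sum_j\int_{\omega\le3}\frac{e^{-c(t/t_j)|V-V_0|}}{(1+t_j|\omega-2|)^{3/4}}\,d\theta
\lesssim\eps_2\sum_j\min\Big\{\frac{t_j}t,\ \frac1{t_j^{1/2}t^{1/4}}\Big\}\lesssim\eps_2t^{-1/2}.
\]
By \eqref{ubound}, $\|u(t)\|_{L^\infty}\lesssim\min\{1,\eps_2\log(2t)\}\,t^{-1/2}$.

Finally, $v=\Omega w+\xi Y$ and $w=u/\sqrt6+O(\eps_2t^{-3/2+})$. So \eqref{Ombound} and Corollary~\ref{cons}(1) give \eqref{sharp}. Since $\log(2t)\lesssim t^\delta$, this improves \eqref{H1} when $M$ is large. \qed

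\begin{thebibliography}{99}

\bibitem{BCS} P.~Bizo\'n, T.~Chmaj, N.~Szpak, \emph{Dynamics near the threshold for blowup in the one-dimensional focusing nonlinear Klein--Gordon equation}, J. Math. Phys. 52 (2011).

\bibitem{CDKP} G.~Chen, G.~Y.~Diebou, A.~Kairzhan, F.~Pusateri, \emph{Global dynamics for the 1d quartic Klein--Gordon equation with an internal mode}, arXiv:2610.06456.

\bibitem{CLY} G.~Chen, Y.~Li, Z.~Yang, \emph{Asymptotic stability of moving kinks with an internal mode}, arXiv:2611.13279.

\bibitem{CLL} G.~Chen, J.~Liu, B.~Lu, \emph{Long-time asymptotics and stability for the sine-Gordon equation}, preprint (2020).

\bibitem{CL24} G.~Chen, J.~L\"uhrmann, \emph{Asymptotic stability of the sine-Gordon kink}, preprint (2024).

\bibitem{DZ93} P.~Deift, X.~Zhou, \emph{A steepest descent method for oscillatory Riemann--Hilbert problems. Asymptotics for the MKdV equation}, Ann. of Math. 137 (1993).

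\bibitem{DZ02} P.~Deift, X.~Zhou, \emph{Perturbation theory for infinite-dimensional integrable systems on the line. A case study}, Acta Math. 188 (2002).

\bibitem{DM} M.~Dieng, K.~McLaughlin, \emph{Long-time asymptotics for the NLS equation via dbar methods}, arXiv:0805.2807.

\bibitem{FT} L.~Faddeev, L.~Takhtajan, \emph{Hamiltonian Methods in the Theory of Solitons}, Springer, 1987.

\bibitem{GP} P.~Germain, F.~Pusateri, \emph{Quadratic Klein--Gordon equations with a potential in one dimension}, Forum Math. Pi 10 (2022).

\bibitem{Hunt} R.~Hunt, \emph{On the convergence of Fourier series}, in: Orthogonal Expansions and their Continuous Analogues, Southern Illinois Univ. Press, 1968.

\bibitem{Kaup} D.~J.~Kaup, \emph{A perturbation expansion for the Zakharov--Shabat inverse scattering transform}, SIAM J. Appl. Math. 31 (1976).

\bibitem{KMM} M.~Kowalczyk, Y.~Martel, C.~Mu\~noz, \emph{Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes}, J. Eur. Math. Soc. 24 (2022).

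\bibitem{KNS} J.~Krieger, K.~Nakanishi, W.~Schlag, \emph{Global dynamics above the ground state energy for the one-dimensional NLKG equation}, Math. Z. 272 (2012).

\bibitem{Li23} Y.~Li, \emph{Dispersive estimates for 1D matrix Schr\"odinger operators with threshold resonance}, Calc. Var. Partial Differential Equations 63 (2024).

\bibitem{Li25} Y.~Li, \emph{Asymptotic stability of solitary waves for the 1D focusing cubic Schr\"odinger equation}, arXiv preprint (October 2025).

\bibitem{LL23} Y.~Li, J.~L\"uhrmann, \emph{Soliton dynamics for the 1D quadratic Klein--Gordon equation with symmetry}, J. Differential Equations 344 (2023).

\bibitem{LL24} Y.~Li, J.~L\"uhrmann, \emph{Asymptotic stability of solitary waves for the 1D focusing cubic Schr\"odinger equation under even perturbations}, preprint (2024).

\bibitem{LLSS} H.~Lindblad, J.~L\"uhrmann, W.~Schlag, A.~Soffer, \emph{On modified scattering for 1D quadratic Klein--Gordon equations with non-generic potentials}, Int. Math. Res. Not. (2023).

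\bibitem{LLS} H.~Lindblad, J.~L\"uhrmann, A.~Soffer, \emph{Asymptotics for 1D Klein--Gordon equations with variable coefficient quadratic nonlinearities}, Arch. Ration. Mech. Anal. 241 (2021).

\bibitem{LS23} J.~L\"uhrmann, W.~Schlag, \emph{Asymptotic stability of the sine-Gordon kink under odd perturbations}, Duke Math. J. 172 (2023).

\bibitem{LS24} J.~L\"uhrmann, W.~Schlag, \emph{On codimension one stability of the soliton for the 1D focusing cubic Klein--Gordon equation}, Commun. Amer. Math. Soc. 4 (2024).

\bibitem{MM} K.~McLaughlin, P.~Miller, \emph{The $\bar\partial$ steepest descent method and the asymptotic behavior of polynomials orthogonal on the unit circle with fixed and exponentially varying nonanalytic weights}, Int. Math. Res. Pap. (2006).

\bibitem{PP} J.~M.~Palacios, F.~Pusateri, \emph{Local energy control in the presence of a zero-energy resonance}, preprint (2024).

\bibitem{Sh} J.~Shatah, \emph{Normal forms and quadratic nonlinear Klein--Gordon equations}, Comm. Pure Appl. Math. 38 (1985).

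\end{thebibliography}

\end{document}
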